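\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4}
\usepackage{hyperref}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Prod}{Prod}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\osc}{osc}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\IP}{\mathbb P}
\newcommand{\BB}{\mathscr B}
\newcommand{\CC}{\mathscr C}
\newcommand{\DD}{\mathscr D}
\newcommand{\EE}{\mathscr E}
\newcommand{\HH}{\mathscr H}
\newcommand{\LL}{\mathscr L}
\newcommand{\TT}{\mathscr T}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\overline\partial}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
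\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Smooth convergence of balanced metrics on singular K\"ahler-Einstein varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the anticanonically balanced metrics of a K-stable log Fano
variety converge to its singular K\"ahler-Einstein metric, uniformly at the
level of potentials and smoothly on the regular locus, at a polynomial rate.
The same holds for Calabi-Yau and canonically polarized pairs with arbitrary
klt singularities. The proof replaces Donaldson's perturbation argument by two
a priori estimates for the balancing equation, a uniform estimate and an
interior regularity theorem. We then show that the optimal rate of convergence
of Donaldson's iterations is governed by the first eigenvalue of the singular
K\"ahler-Einstein metric.
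\end{abstract}

\section{Introduction}

The K\"ahler-Einstein metric of a projective variety is produced by
transcendental methods, and a basic problem is to recover it from the
projective embeddings of the variety. On manifolds, this is achieved by the
\emph{balanced metrics} of Donaldson \cite{Don01,Don09}. Many of the most
important K\"ahler-Einstein metrics, however, live on singular varieties, such
as canonical models and the limits which compactify the moduli spaces of Fano
manifolds. The purpose of this paper is to show that balanced metrics recover
these metrics as well, together with their curvature and their spectrum.

Let $X$ be a normal projective variety of dimension $n$, and let $D$ be an
effective $\Q$-divisor, possibly zero, such that $(X,D)$ is klt. We assume that
\begin{equation}
-(K_X+D)\sim_\Q\kappa L\,,
\end{equation}
for a very ample line bundle $L$ and some $\kappa\in\Q$. The cases $\kappa>0$,
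$\kappa=0$ and $\kappa<0$ are those of \emph{log Fano}, \emph{Calabi-Yau} and
\emph{canonically polarized} pairs. We call
$\Om:=X_{\rm reg}\setminus{\rm Supp}\,D$ the \emph{regular locus}.

Embed $X$ in $\IP^N$ by the sections of $L$, and let $h_0$ be the Fubini-Study
metric on $L$, with curvature form $\om_0\in c_1(L)$. By a \emph{potential} we
mean a bounded $\om_0$-psh function $\ph$, and we write
$\om_\ph:=\om_0+dd^c\ph$, where $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\dbar$.
The metric $h_0e^{-\ph}$ induces a metric on $-(K_X+D)$, hence a volume form on
$\Om$, whose mass is finite by the klt condition. We normalize it to a
probability measure $\nu_\ph$, so that with $\mu:=\nu_0$,
\begin{equation}
\nu_\ph=\frac{e^{-\kappa\ph}\mu}{\int_Xe^{-\kappa\ph}\,d\mu}\,.
\end{equation}
A potential is \emph{K\"ahler-Einstein} if $\MA(\ph):=\om_\ph^n/V$ equals
$\nu_\ph$, where $V:=L^n$. Throughout the paper, we make the following
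assumption:
\begin{equation}\label{hyp}
\text{either }\kappa\leq0,\text{ or }\kappa>0\text{ and }(X,D)\text{ is K-stable.}
\end{equation}
There is then a K\"ahler-Einstein potential $\ph_\infty$, unique up to a
constant, and $\om_\infty:=\om_{\ph_\infty}$ is a smooth K\"ahler form on $\Om$.
For $\kappa\leq0$, this is due to Eyssidieux, Guedj and Zeriahi \cite{EGZ}. For
$\kappa>0$, uniqueness and regularity are proved in \cite{BBEGZ}, and
K-stability is equivalent to the existence of $\ph_\infty$ together with the
finiteness of $\Aut(X,D)$ by \cite{Ber16,BX,LTW,LXZ}. We only use it in this
form.

Set $\HH_p:=H^0(X,L^p)$ and $n_p:=\dim\HH_p$, and write $\Prod(\HH_p)$ for the
symmetric space of Hermitian products on $\HH_p$. Pointwise norms of sections
are taken with respect to $h_0$. For $H\in\Prod(\HH_p)$ with orthonormal basis
$\{s_j\}$ and for a potential $\ph$, we set
\begin{equation}
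\FS(H):=\frac1p\log\sum_{j=1}^{n_p}|s_j|^2\,,\qquad
\Hilb(\ph)(s,s):=n_p\int_X|s|^2e^{-p\ph}\,d\nu_\ph\,.
\end{equation}
A potential is \emph{balanced} at level $p$ if $\ph=\FS(\Hilb(\ph))$. The metric
$h_0e^{-\ph}$ is then anticanonically balanced, $\nu$-balanced or canonically
balanced in the sense of \cite{Don09}, according to the sign of $\kappa$. This
notion does not depend on $h_0$. Our main result is the following.

\begin{theorem}\label{mainth}
Under assumption \eqref{hyp}, there is for every large $p$ a balanced potential
$\ph_p$ at level $p$, unique up to a constant. If we normalize it by
$\int\ph_p\,d\mu=\int\ph_\infty\,d\mu$, then $\ph_p\to\ph_\infty$ uniformly on
$X$. Furthermore, there exists $\tau>0$ such that for any compact $K\subset\Om$
and any $m\in\N$, we have
\begin{equation}\label{mainfla}
\left|\,\om_{\ph_p}-\om_\infty\,\right|_{\CC^m(K)}\leq C_{K,m}\,p^{-\tau}\,.
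\end{equation}
\end{theorem}

For Fano manifolds, smooth convergence was announced by Keller \cite{Kel} and
proved by Takahashi \cite{Tak} and Ioos \cite{Ioo}. For a fixed smooth volume
form on a manifold, it is due to Donaldson, Wang and Keller
\cite{Don09,Wan,Kel}. The variational method of Berman, Boucksom, Guedj and
Zeriahi \cite{BBGZ}, developed further in the Fano case by Berman and Witt
Nystr\"om \cite{BW}, gives existence and convergence as currents, see also
\cite{RTZ}. We claim no novelty for these two points, which we reprove in a
quantitative form. The content of Theorem \ref{mainth} is the uniform and smooth
convergence, with no assumption on the klt singularities.

Even for smooth $X$, Theorem \ref{mainth} covers the K\"ahler-Einstein metrics
with cone singularities along $D$. It also applies to every projective manifold
of general type, through its canonical model \cite{BCHM}: in sufficiently
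divisible degrees, the canonically balanced metrics converge smoothly on the
open set where the map to the canonical model is an open embedding. By contrast,
the original theorem of Donaldson \cite{Don01}, which uses the Liouville volume
form, cannot hold in this generality, since K\"ahler-Einstein orbifolds may be
asymptotically Chow unstable \cite{Oda}, see also \cite{WX}. A weighted
substitute for cyclic orbifolds was found by Ross and Thomas \cite{RT}, and
projective embeddings of degenerating K\"ahler-Einstein manifolds are studied by
Sun in \cite{Sun}.

The known proofs of smooth convergence solve the balancing equation to high
order in $1/p$ by means of the Bergman kernel expansion, and then perturb. This
requires the expansion on all of $X$, and it fails near singular points. We
treat the balancing equation instead as a nonlinear elliptic equation, and prove
a priori estimates for its solutions. Proposition \ref{moser} is a
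finite-dimensional form of the uniform estimate of Yau \cite{Yau} and Ko\l
odziej \cite{Kol}. It is proved by a Moser iteration, in which auxiliary
balanced metrics of lower level play the role of the auxiliary Monge-Amp\`ere
equations of Guedj and Lu \cite{GL} and of Guo, Phong and Tong \cite{GPT}.
Theorem \ref{interior} then upgrades uniform convergence to smooth convergence
on $\Om$. Its model is the small perturbation theorem of Savin \cite{Sav}, from
which we borrow the sliding of paraboloids and the improvement of flatness.
Our equation is nonlocal at the scale $p^{-1/2}$, so the iteration has to stop
just above this scale, where Cauchy estimates take over.

Balanced metrics are computed by iterating the \emph{Donaldson map}
$\TT:=\Hilb\circ\FS$ on $\Prod(\HH_p)$, whose fixed points are the
\emph{balanced products}. Let $\Delta$ be the Friedrichs extension of the
nonnegative Riemannian Laplacian of $(\Om,\om_\infty)$. We will see that its
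spectrum is a discrete sequence $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$.

\begin{theorem}\label{gapth}
Under assumption \eqref{hyp}, we have $\lambda_1>4\pi\kappa$, and for every
large $p$ there is $\beta_p\in\,]0,1[$ with the following property. For any
$H\in\Prod(\HH_p)$, there are a balanced product $H'$ and $C>0$ such that
\begin{equation}\label{expcv}
{\rm dist}\big(\TT^i(H),H'\big)\leq C\beta_p^i\quad\text{for all }i\in\N\,.
\end{equation}
No smaller number has this property, and as $p\to+\infty$,
\begin{equation}\label{betap}
\beta_p=1-\frac{\lambda_1-4\pi\kappa}{4\pi p}+o(p^{-1})\,.
\end{equation}
\end{theorem}

For Fano manifolds, this is due to Ioos \cite[Th.\,1.2]{Ioo}, building on
\cite{Ber13,IKPS}. The new point is that the singularities create no additional
slow modes. In fact, Theorem \ref{spec} recovers every $\lambda_j$ from the
quantum channel of the balanced metrics. Our error terms are weaker than those
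of \cite{Ioo} for manifolds: the exponent $\tau$ comes from the \L ojasiewicz
inequality and is not explicit, and the remainder in \eqref{betap} is not
quantified.

\section{General Set-up}

In this Section, we recall the energy functionals of the problem and compare
them with their finite-dimensional versions. The level $p$ is always large, and
$C,c$ denote positive constants which do not depend on it.

\subsection{K\"ahler-Einstein metrics and energy functionals}

The facts in this subsection can be found in \cite{EGZ,BBGZ,BBEGZ}. On a log
resolution, $\mu$ has a density in $L^q$ for some $q>1$, so that there is
$\alpha_0\in\,]0,1]$ with
\begin{equation}\label{skoda}
\int_Xe^{-\alpha_0\chi}\,d\mu\leq C\quad\text{for all $\om_0$-psh $\chi$ with }\sup\chi=0\,.
\end{equation}
For a potential $\ph$, set
\[
E(\ph):=\frac1{(n+1)V}\sum_{j=0}^n\int_X\ph\,\om_\ph^j\wedge\om_0^{n-j}\,,\qquad
\LL(\ph):=-\frac1\kappa\log\int_Xe^{-\kappa\ph}\,d\mu\,,
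\]
with $\LL(\ph):=\int\ph\,d\mu$ if $\kappa=0$. The minimizers of the \emph{Ding
functional} $\DD:=\LL-E$ are exactly the potentials $\ph_\infty+{\rm const}$. If
$\kappa>0$, the existence of $\ph_\infty$ and the finiteness of $\Aut(X,D)$ give
by \cite{Dar} a constant $\delta_0\in\,]0,1[$ such that
\begin{equation}\label{coer}
\DD(\ph)\geq\delta_0\,(\sup\ph-E(\ph))-C\,.
\end{equation}

A path of potentials $\psi_t$ is \emph{psh} if $\psi_{{\rm Re}\,\zeta}(x)$ is
locally bounded and $\om_0$-psh in $(x,\zeta)$. The functional $E$ is upper
semicontinuous in $L^1$, is convex along psh paths, and satisfies
$E(\ph)\leq\int\ph\,\MA(0)$. Any two potentials are joined by a
\emph{geodesic}, which is a psh path, uniformly Lipschitz in $t$, along which
$E$ is affine.

\begin{theorem}[\cite{Bern,PT}]\label{direct}
Let $q\geq0$ be an integer with $q+\kappa\geq0$, and let $\psi_t$ be a psh path.
Then minus the logarithm of the determinant of the product
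$\int|s|^2e^{-(q+\kappa)\psi_t}d\mu$ on $\HH_q$ is convex in $t$.
\end{theorem}

To put this in its usual form, take a log resolution $\pi:Y\to X$ and write
$\pi^*(K_X+D)=K_Y+B-F$, with $F$ effective, integral and exceptional, and $B$
with coefficients in $[0,1[$. Then $\HH_q=H^0(Y,K_Y+M)$ for a line bundle
$M\sim_\Q(q+\kappa)\pi^*L+B$. Our product is the $L^2$-product of a semipositive
metric on $M$ with trivial multiplier ideal, and the statement is the positivity
of the determinant of the direct image.

We will also use H\"ormander's estimate on $\Om$ and on its intersections with
small balls of $\IP^N$. These manifolds carry complete K\"ahler metrics, so that
\cite{Dem} applies. Seen as a metric on $K_\Om^*$, the volume form
$e^{-\kappa\ph}\mu$ has curvature $\kappa\,\om_\ph$. Holomorphic sections which
are square integrable for $\mu$ extend across $D\cap X_{\rm reg}$ because $D$ is
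effective, and then across the singular set because $X$ is normal.

\subsection{Balanced metrics}

Given a probability measure $\nu$, we say that a continuous potential $\ph$ is
\emph{$\nu$-balanced} at level $p$ if for all $x\in X$,
\begin{equation}\label{bal}
\max_{s\in\HH_p\setminus\{0\}}\frac{|s(x)|^2e^{-p\ph(x)}}{\int_X|s|^2e^{-p\ph}\,d\nu}=n_p\,.
\end{equation}
Thus $\ph$ is balanced if and only if it is $\nu_\ph$-balanced. If $\nu$ has a
positive continuous density with respect to $\mu$, then $\log|s|$ is
$\nu$-integrable for all $s\neq0$, and $\nu$-balanced potentials exist at every
level $p\geq1$ by \cite{BLY} and \cite[Prop.\,4]{Don09}.

For $H\in\Prod(\HH_p)$, let $\Pi_H(x)$ be the \emph{coherent state projector},
that is, the rank one orthogonal projector which kills the sections vanishing at
$x$. The \emph{Berezin symbol} of a Hermitian endomorphism $A$ is
$\sigma_H(A):=\Tr[A\Pi_H]$. We have
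\begin{equation}\label{Tfla}
\TT(H)=H(M_H\,\cdot,\cdot)\,,\qquad M_H:=n_p\int_X\Pi_H\,d\nu_{\FS(H)}\,,\qquad\Tr M_H=n_p\,.
\end{equation}

For large $p$, the space $\HH_p$ is a quotient of $\HH_1^{\otimes p}$, and we
write $H_*$ for the quotient product. It satisfies
\[
\FS(H_*)=0\,,\qquad\Tr[\Pi_{H_*}(x)\Pi_{H_*}(y)]=\varrho(x,y)^p\,,\qquad
\varrho(x,y):=\frac{|\langle x,y\rangle|^2}{|x|^2|y|^2}\,.
\]
Given $H$, choose an $H_*$-orthonormal basis $\{s_j\}$ and real numbers $a_j$
such that $\{e^{pa_j/2}s_j\}$ is $H$-orthonormal. We call the $a_j$ the
\emph{weights} of $H$, and we set
\[
E_p(H):=\frac1{n_p}\sum_ja_j=-\frac{1}{pn_p}\log\frac{\det H}{\det H_*}\,,\qquad
\DD_p(H):=\LL(\FS(H))-E_p(H)\,.
\]
The functional $\DD_p$ is invariant under scaling of $H$. The next Lemma is
standard, see \cite{Don09,Ber13,BBGZ}.

\begin{lem}\label{basic}
We have $\LL(\FS(\Hilb(\ph)))\leq\LL(\ph)$ and $E_p(\TT(H))\geq E_p(H)$, with
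equality in the latter only if $\TT(H)=H$. The functional $\DD_p$ is convex
along geodesics, and its minimizers are the balanced products.
\end{lem}
\begin{proof}
Write $\FS(\Hilb(\ph))=\ph+\frac1p\log\rho$, so that $\int\rho\,d\nu_\ph=1$. The
difference of the values of $\LL$ is $\frac1p$ times the logarithm of the mean
of $\rho$ of order $-\kappa/p\leq1$, hence is nonpositive. The second inequality
is the arithmetic-geometric mean inequality for $M_H$. Along a geodesic
$H_t=H(e^{tA}\cdot,\cdot)$, we have $\frac d{dt}\FS(H_t)=-\frac1p\sigma_{H_t}(A)$
and
\begin{equation}\label{dDp}
p\,\frac d{dt}\DD_p(H_t)=\frac{\Tr A}{n_p}-\int_X\sigma_{H_t}(A)\,d\nu_{\FS(H_t)}\,,
\end{equation}
so that the critical points are the solutions of $M_H={\rm Id}$. Finally,
$E_p(H_t)$ is affine and $\FS(H_t)$ is a psh path, in particular convex in $t$.
Thus $\LL(\FS(H_t))$ is convex, by H\"older's inequality if $\kappa\leq0$ and by
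Theorem \ref{direct} with $q=0$ if $\kappa>0$.
\end{proof}

\subsection{Comparison of the energies}

\begin{lem}\label{comp}
There exists $\tau_0>0$ such that the following hold.
\begin{itemize}
\item[$(1)$] For $s\in\HH_p$, we have $\sup|s|^2\leq H_*(s,s)\leq e^{Cp}\sup|s|^2$.
\item[$(2)$] For $H\in\Prod(\HH_p)$, we have
$E(\FS(H))\geq E_p(H)-Cp^{-\tau_0}\max_j|a_j|$.
\item[$(3)$] We have $E_p(\Hilb(\ph_\infty))\geq E(\ph_\infty)-Cp^{-\tau_0}$.
\end{itemize}
\end{lem}
\begin{proof}
The first inequality in (1) follows from $\FS(H_*)=0$. Apply the open mapping
theorem to the restriction of entire functions on $\C^{N+1}$ to the cone over
$X$. It gives $R>0$ such that any $s$ has an extension bounded by
$CR^p\sup|s|$ on the unit ball. The homogeneous part of degree $p$ of this
extension gives the second inequality.

Balls of radius $r$ have $\MA(0)$-measure at most $Cr^{2n}$, so that
\begin{equation}\label{crude}
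n_p\int_X\varrho(x,\cdot)^p\,\MA(0)\leq C\quad\text{for all }x\in X\,.
\end{equation}
Let $d(x)$ be the distance from $x$ to $X\setminus\Om$, truncated at $1/2$. The
variety $X$ and the density $g:=d\mu/d\MA(0)$ are semialgebraic. By the \L
ojasiewicz inequality, there is $b>0$ such that for $x\in\Om$, the set
$X\cap B(x,d(x)^b)$ is a graph over its tangent space with second derivatives at
most $d(x)^{-b}$, on which $|d\log g|\leq d(x)^{-b}$. Take $\tau_1>0$ small and
set $\Om_p:=\{d\geq p^{-\tau_1}\}$. The complement of $\Om_p$ has
$\MA(0)$-measure $O(p^{-2\tau_1})$. Laplace's method on the ball of radius
$p^{-2/5}$ gives, uniformly in $x\in\Om_p$,
\begin{equation}\label{laplace}
\begin{split}
n_p\int_X\varrho(x,\cdot)^p\,\MA(0)&=1+O(p^{-1/5})\,,\\
n_p\int_X\varrho(x,\cdot)^p\,d\mu&=g(x)\,(1+O(p^{-1/5}))\,.
\end{split}
\end{equation}
We take $\tau_0:=\min(\tau_1,1/10)$.

To prove (2), set $M:=n_p\int\Pi_{H_*}\MA(0)$. Then $\Tr M=n_p$, and
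\eqref{crude} and \eqref{laplace} give $\Tr[(M-{\rm Id})^2]\leq Cn_pp^{-2\tau_0}$.
The diagonal entries $m_j=n_p\int|s_j|^2\MA(0)$ of $M$ thus satisfy
$\sum|m_j-1|\leq Cn_pp^{-\tau_0}$. The convexity of $E$ along the psh path
$\frac1p\log\sum e^{pta_j}|s_j|^2$ gives
$E(\FS(H))\geq\frac1{n_p}\sum a_jm_j$, hence (2).

To prove (3), we may assume that $\int e^{-\kappa\ph_\infty}d\mu=1$. Let $\psi_t$
be the geodesic from $0$ to $\ph_\infty$, and set
$G_t(s,s):=n_p\int|s|^2e^{-(p+\kappa)\psi_t}d\mu$. Then $G_1=\Hilb(\ph_\infty)$
and $G_0=\TT(H_*)$, so that $E_p(G_0)\geq0$. Theorem \ref{direct} gives
\[
E_p(G_1)\geq\frac d{dt}\Big|_{t=0}E_p(G_t)=\Big(1+\frac\kappa p\Big)\int_X\dot\psi_0\,d\mu_p\,,
\]
where $\mu_p:=e^{p\FS(G_0)}\mu$ is a probability measure. Testing with the
section $\langle\cdot,x\rangle^p$ and using \eqref{laplace}, we get
$\mu_p\geq(1-Cp^{-1/5})\MA(0)$ on $\Om_p$. Hence $\mu_p-\MA(0)$ has total
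variation $O(p^{-\tau_0})$. Finally $\dot\psi_0$ is bounded, and
$tE(\ph_\infty)=E(\psi_t)\leq\int\psi_t\MA(0)$ gives
$E(\ph_\infty)\leq\int\dot\psi_0\MA(0)$.
\end{proof}

\section{Uniform convergence of the balanced metrics}

In this Section, we show that balanced potentials exist and converge uniformly
on $X$.

\subsection{Existence}

Let us call $H$ \emph{normalized} if its largest weight is $0$, and then set
$J:=-E_p(H)\geq0$. By Lemma \ref{comp}\,(1), a normalized product satisfies
$-C\leq\sup\FS(H)\leq0$.

\begin{lem}\label{tail}
For any $t\geq1$, there is $C_t>0$ such that for all large $p$ and all
normalized $H$, we have $\log\int e^{-t\FS(H)}d\mu\leq C_t(1+J)$.
\end{lem}
\begin{proof}
Set $q:=\lfloor\alpha_0p/t\rfloor$, and choose $\vartheta>0$, depending only on
$t$, with $n_q>\vartheta n_p$. The span $W$ of the $s_j$ with
$a_j\geq-J/\vartheta$ has codimension at most $\vartheta n_p$. For each
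homogeneous coordinate $z_i$, there is thus $g_i\in\HH_q$ with $\sup|g_i|=1$ and
$z_i^{p-q}g_i\in W$. By Lemma \ref{comp}\,(1), this section has squared $H$-norm
at most $e^{p(C+J/\vartheta)}$. At each point of $X$, some $|z_i|^2$ is at least
$1/(N+1)$, so that
\[
e^{-t\FS(H)}\leq e^{t(C+J/\vartheta)}\sum_{i=0}^N|g_i|^{-2t/p}\,.
\]
As $tq/p\leq\alpha_0$, we conclude by \eqref{skoda} with
$\chi=\frac1q\log|g_i|^2$.
\end{proof}

\begin{prop}\label{exist}
For all large $p$ and all normalized $H$, we have $\DD_p(H)\geq cJ-C$. In
particular, balanced products exist, and the normalized ones satisfy $J\leq C$.
\end{prop}
\begin{proof}
Write $\ph:=\FS(H)$. If $\kappa\leq0$, then $\LL(\ph)\geq\int\ph\,d\mu\geq-C$ by
\eqref{skoda}, which proves the inequality. Assume that $\kappa>0$. By Lemma
\ref{tail}, we can choose $T=C'(1+J)$ such that
\[
\int_{\{\ph<-T\}}e^{-\kappa\ph}\,d\mu\leq e^{-\kappa T}\int_Xe^{-2\kappa\ph}\,d\mu\leq1\,.
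\]
Let $\ph'$ be the Fubini-Study potential obtained by replacing each weight $a_j$
by $\max(a_j,-T)$. Then $\ph\leq\ph'\leq0$ and
$\ph'\leq\max(\ph,-T)+\frac1p\log2$. It follows that
$\int e^{-\kappa\ph}d\mu\leq3\int e^{-\kappa\ph'}d\mu$. Using \eqref{coer} and
Lemma \ref{comp}\,(2), we get
\[
\LL(\ph)\geq\LL(\ph')-C\geq(1-\delta_0)E(\ph')-C\geq-(1-\delta_0)J-Cp^{-\tau_0}T-C\,.
\]
This proves the inequality for large $p$. Normalized products with bounded $J$
form a compact set, so that $\DD_p$ attains its minimum, which is at most
$\DD_p(H_*)=0$. We conclude by Lemma \ref{basic}.
\end{proof}

\subsection{The uniform estimate}

The following estimate only uses the balancing equation \eqref{bal}.

\begin{prop}\label{moser}
Let $\nu$ be a probability measure with positive continuous density with respect
to $\mu$. Assume that $\int e^{-\alpha\chi}d\nu\leq K$ for some
$\alpha\in\,]0,1]$ and all $\om_0$-psh $\chi$ with $\sup\chi=0$. Let $\ph$ be
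$\nu$-balanced at level $p$, and let $\eta=\frac1m\log\sum_i|t_i|^2$ for sections
$t_i\in\HH_m$ without common zero. Then for $1\leq t\leq\alpha p/(8m)$,
\[
\sup_X(\eta-\ph)\leq\frac1t\log\int_Xe^{t(\eta-\ph)}\,d\nu
+C\,\frac{1+\log t+\osc\eta}t+C\,\frac{m\log p}p\,,
\]
where $C$ only depends on $(X,L)$, $\alpha$ and $K$.
\end{prop}
\begin{proof}
Set $u:=\eta-\ph$ and $F(t):=\frac1t\log\int e^{tu}d\nu$. Let $t\leq p/2$, and let
$1\leq q\leq p$ be congruent to $p$ modulo $m$. Consider the probability measure
$\nu':=e^{t(u-F(t))}\nu$, and let $\chi$ be $\nu'$-balanced at level $q$, with
$\sup\chi=0$. Let $x$ be a maximum point of
\[
w:=(p-t)u+q(\chi-\eta)\,.
\]
By \eqref{bal}, there is $g\in\HH_q$ with $|g(x)|^2=e^{q\chi(x)}$ and
$\int|g|^2e^{-q\chi}d\nu'=1/n_q$. Taking a power of a linear combination of the
$t_i$, we also find $g'\in\HH_{p-q}$ with $|g'|^2\leq e^{(p-q)\eta}$, with
equality at $x$. The section $s:=gg'\in\HH_p$ satisfies
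\[
|s|^2e^{-p\ph}\leq|g|^2e^{-q\chi}\,e^{w+tu}\,,
\]
with equality at $x$. Hence \eqref{bal} for $\ph$ gives
$e^{w(x)+tu(x)}\leq(n_p/n_q)\,e^{w(x)+tF(t)}$, which bounds $u(x)$. Combining this
with $w\leq w(x)$, we get on all of $X$
\begin{equation}\label{step}
u\leq F(t)+\frac1t\log\frac{n_p}{n_q}+\frac{2q}p\,(\osc\eta-\chi)\,.
\end{equation}

If $t\leq\alpha p/(8m)$, we can choose $q$ between $\alpha p/(8t)$ and
$\alpha p/(4t)$. Then $n_p/n_q\leq Ct^n$ and $4tq/p\leq\alpha$. Multiplying
\eqref{step} by $2t$, exponentiating and integrating, we obtain
\[
F(2t)\leq F(t)+C\,\frac{1+\log t+\osc\eta}t\,.
\]
We iterate this inequality until we reach an exponent $t_*$ between
$\alpha p/(8m)$ and $\alpha p/(4m)$. The errors add up to a multiple of the first
one.

Finally, repeat the proof of \eqref{step} at the exponent $t_*$ with
$0\leq q<m$, $\chi=0$ and $g=\langle\cdot,x\rangle^q/|x|^q$. The integral of
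$|g|^2$ is now at most $1$, so that
$\sup u\leq F(t_*)+t_*^{-1}\log n_p+(2m/p)\osc\eta$. This gives the result.
\end{proof}

\subsection{Convergence of the potentials}

From now on, $H_p$ denotes any balanced product at level $p$. We write
$\ph_p:=\FS(H_p)$, $\om_p:=\om_{\ph_p}$, $\nu_p:=\nu_{\ph_p}$ and
$\nu_\infty:=\MA(\ph_\infty)$.

\begin{prop}\label{unif}
We have $\DD(\ph_p)\leq\DD(\ph_\infty)+Cp^{-\tau_0}$. If $\ph_p$ is normalized as
in Theorem \ref{mainth}, then $\ph_p\to\ph_\infty$ uniformly on $X$.
\end{prop}
\begin{proof}
Scale $H_p$ at first so that its largest weight is $0$. By Lemma \ref{tail} and
Proposition \ref{exist}, the integrals $\int e^{-t\ph_p}d\mu$ are bounded for
each fixed $t$. In particular, the density of $\nu_p$ is bounded in $L^2(\mu)$.
By \eqref{skoda} and the Cauchy-Schwarz inequality, Proposition \ref{moser}
applies to $\nu_p$ with $\alpha=\alpha_0/2$ and with $K$ independent of $p$.
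Taking $\eta=0$ and $m=t=1$, we get $|\ph_p|\leq C$.

It follows that $H_p=\Hilb(\ph_p)\leq e^{Cp}H_*$, so that the weights of $H_p$
are bounded. Lemmas \ref{basic} and \ref{comp} now give
\[
\DD(\ph_p)\leq\DD_p(H_p)+Cp^{-\tau_0}\leq\DD_p(\Hilb(\ph_\infty))+Cp^{-\tau_0}
\leq\DD(\ph_\infty)+C'p^{-\tau_0}\,.
\]
Every $L^1$-limit point of $\ph_p$ therefore minimizes $\DD$. With the
normalization of Theorem \ref{mainth}, we deduce that $\ph_p\to\ph_\infty$ in
$L^1(\mu)$.

By \cite[Th.\,B]{CGZ}, the function $\ph_\infty$ extends to an $\om_0$-psh
function on $\IP^N$. The extension is a decreasing limit of smooth potentials,
and these are uniform limits of Fubini-Study potentials. We thus get a uniformly
bounded sequence $\eta_j\geq\ph_\infty$, of the form allowed in Proposition
\ref{moser}, which converges pointwise to $\ph_\infty$. For fixed $j$ and $t$,
that Proposition gives
\[
\limsup_{p\to+\infty}\,\sup_X(\eta_j-\ph_p)\leq\frac1t\log\int_Xe^{t(\eta_j-\ph_\infty)}\,d\nu_\infty
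+C\,\frac{1+\log t}t\,.
\]
The right hand side is arbitrarily small if we choose first $t$ and then $j$
large. On the other hand, Hartogs' lemma on a resolution gives
$\limsup_p\sup(\ph_p-\eta_j)\leq0$. Hence $\ph_p$ is a Cauchy sequence for the
uniform norm.
\end{proof}

\section{Interior regularity}

In this Section, we prove the following result.

\begin{theorem}\label{interior}
The potentials $\ph_p$ converge to $\ph_\infty$ in $\CC^m(K)$ for all $m\in\N$ and
all compact $K\subset\Om$.
\end{theorem}

\subsection{Localization}

Near a point of $\Om$, trivialize $L$ and write $h_0=e^{-\Phi_0}$. The logarithm
of the density of $e^{\kappa\Phi_0}\mu$ is pluriharmonic, so we can choose
coordinates on a small ball $B\subset\C^n$ in which
$\mu=e^{-\kappa\Phi_0}d\lambda$, with $d\lambda$ the Lebesgue measure. Set
\[
k:=p+\kappa\,,\qquad\Phi:=\Phi_0+\ph_p\,,\qquad\Psi:=\Phi_0+\ph_\infty\,,\qquad
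\|s\|^2:=\int_X|s|^2e^{-k\ph_p}\,d\mu\,.
\]
In this Section, sections are identified with functions on $B$. The integrand of
$\|s\|^2$ then reads $|s|^2e^{-k\Phi}d\lambda$, and \eqref{bal} becomes
\begin{equation}\label{balloc}
\max_{s\in\HH_p\setminus\{0\}}\frac{|s(x)|^2e^{-k\Phi(x)}}{\|s\|^2}=\Big(\frac k\pi\Big)^ne^{f(x)}\,,
\qquad f:=b_p-\kappa\Phi\,,
\end{equation}
where $e^{b_p}=(\pi/k)^nn_p/\int e^{-\kappa\ph_p}d\mu$. Since $n_p\sim Vp^n/n!$,
Proposition \ref{unif} shows that $\Phi\to\Psi$ and
$f\to\log\det(\Psi_{j\bar l})$ uniformly on $B$. All estimates below are uniform
on compact subsets of $B$. We write $k^{o(1)}$ for a quantity which is
$O(k^\eps)$ for all $\eps>0$.

\begin{lem}\label{loc}
Let $\chi\in\CC_c^\infty(B,[0,1])$ be equal to $1$ near $x$, and let $F$ be
holomorphic near its support. Then
\[
\Big(\frac\pi k\Big)^{n/2}e^{-f(x)/2}\,|F(x)|\,e^{-k\Phi(x)/2}
\leq\|\chi F\|+C\,\big\|\,|z-x|^{-n}F\,\dbar\chi\,\big\|\,.
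\]
\end{lem}
\begin{proof}
The function $\xi:=\log(1-\varrho(x,\cdot))$ is nonpositive, $\om_0$-psh and equal
to $\log|z-x|^2+O(1)$ on $B$. The metric on $L^p\otimes K_\Om^*$ defined by $h_0$,
$\mu$ and the weight $(k-n-1)\ph_p+n\xi$ has curvature at least $\om_0$. Since
$\ph_p$ is uniformly bounded, H\"ormander's estimate gives a solution of
$\dbar v=F\dbar\chi$ with $v(x)=0$ and
$\|v\|\leq C\|\,|z-x|^{-n}F\dbar\chi\|$. Apply \eqref{balloc} to
$\chi F-v\in\HH_p$.
\end{proof}

\subsection{Harmonic approximation}

Write $G:=\pi^{-n}e^{-|\zeta|^2}d\lambda$ for the standard Gaussian measure on
$\C^n$, and $G_x$ for its translate centred at $x$. The heart of the proof is
the next Lemma. Its two hypotheses will come from the lower and the upper bound
contained in \eqref{balloc}.

\begin{lem}\label{harm}
For any $\delta>0$, there is $\eps_0>0$ with the following property. Let
$e^{-\rho}\leq\eps\leq\eps_0$, and let $u$ be a continuous function on $B_\rho$
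with $|u|\leq\eps\rho^2$. Assume that for every $x\in B_{\rho/2}$:
\begin{itemize}
\item[$(a)$] $\int_{B(x,\rho/4)}(u-u(x))\,dG_x\geq-\eps_0\eps$;
\item[$(b)$] if $\ell$ is a real affine function with $\ell(x)=u(x)$ and
$u\geq\ell-\frac12|\cdot-x|^2$ on $B(x,\rho/4)$, then
$\int_{B(x,\rho/4)}e^{\ell-u}\,dG_x\geq1-\eps_0\eps$.
\end{itemize}
Then there is a harmonic function $h$ with $|u-h|\leq\delta\eps\rho^2$ on
$B_{\rho/4}$.
\end{lem}
\begin{proof}
Consider a sequence of such data with $\eps_0\to0$, so that $\eps\to0$ and
$\rho\to+\infty$. Extend $u$ by zero and set $v_j(z):=u(\rho z)/(\eps\rho^2)$,
where $j$ is the index of the sequence. We may assume that $v_j$ converges weakly
in $L^\infty$ to some $v$. As in \cite{BS}, let $v^*(z)$ and $v_*(z)$ be the upper
and lower limits of $v_j(z')$ as $j\to+\infty$ and $z'\to z$. It suffices to show
that $v^*$ and $v_*$ coincide on $B_{1/2}$ and are harmonic there.

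\emph{Step 1: the upper limit.} By $(a)$, we have $G*u-u\geq-o(\eps)$ on
$B_{\rho/2}$. Run the random walk with steps of law $G$ for
$\lfloor t\rho^2\rfloor$ steps, starting at $\rho z$ with $z$ in a compact subset
of $B_{1/2}$. By Doob's inequality, it leaves $B_{\rho/2}$ with probability
$O(t^2)$. Optional stopping then gives in the limit
\[
v^*\leq G^t*v+O(t^2)\,,\qquad G^t:=(\pi t)^{-n}e^{-|z|^2/t}\,,
\]
locally uniformly on $B_{1/2}$. By Fatou's lemma, $v\leq v^*$ almost everywhere.
Letting $t\to0$, we see that $v=v^*$ almost everywhere on $B_{1/2}$. We also get
$v^*\leq G^t*v^*+O(t^2)$, so that $v^*$ is subharmonic. As $(v_j-v^*)_+\to0$
pointwise and $v_j\to v^*$ weakly, we have $v_j\to v^*$ in $L^1(B_{1/2})$.

\emph{Step 2: touching from below.} Fix $r'\in\,]0,1/4]$. Let $\bar q$ be a
quadratic polynomial in a fixed bounded set, with $\bar q\leq v_j$ on $B(z,r')$
and equality at $z\in B_{1/2}$. Set $x:=\rho z$ and
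$q(\zeta):=\eps\rho^2\bar q(\zeta/\rho)$, and let $\ell$ be the affine part of $q$
at $x$. We have $u-\ell\geq-C\eps|\cdot-x|^2$ on $B(x,r'\rho)$ and
$u-\ell\geq-C\eps\rho^2$ on $B(x,\rho/4)$. Thus $(b)$ applies for large $j$, and
the complement of $B(x,r'\rho)$ contributes $O(e^{-c\rho^2})=o(\eps)$ to its
integral. Writing $\Delta_0$ for the trace of the real Hessian, we have
$\int e^{\ell-q}dG_x=1-\frac\eps4\Delta_0\bar q+O(\eps^2)$. Subtracting, we get
\begin{equation}\label{touch}
0\leq\int_{B(x,r'\rho)}(1-e^{q-u})\,e^{\ell-q}\,dG_x\leq-\frac\eps4\,\Delta_0\bar q+o(\eps)\,.
\end{equation}

\emph{Step 3: the two limits agree.} Suppose that $v^*(z_0)=m+4\theta$ at some
$z_0\in B_{1/2}$, where $m:=v_*(z_0)$ and $\theta>0$. Fix $r>0$ so small that
$v_j\geq m-2\theta$ on $\overline B(z_0,r)\subset B_{1/2}$ for large $j$. Pass to a
subsequence along which $v_j(z_j)\to m$ for some $z_j\to z_0$.

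Set $a:=16\theta/r^2$. For $y\in B(z_0,r/4)$, let $c_y$ be the minimum of
$v_j+a|\cdot-y|^2$ on $\overline B(z_0,r)$, attained at a point $z_y$. For large
$j$, we have $c_y\leq m+2\theta$, hence $|z_y-y|\leq r/2$. Step 2 thus applies to
$\bar q_y:=c_y-a|\cdot-y|^2$ with $r'=r/4$, and \eqref{touch} at $x_y:=\rho z_y$
gives
\[
\int_{B(x_y,2)}\min(u-q_y,1)\,d\lambda\leq C_na\eps\,.
\]
Here and in the rest of this step, $C_n$ and $c_n$ denote constants depending only
on $n$. By Chebyshev's inequality, we have $0\leq u-q_y\leq C_na\eps$ on
$B(x_y,2)$, outside a set of measure at most $\frac14\lambda(B_{1/2})$.

If $|x_y-x_{y'}|\leq1$, the affine function $q_y-q_{y'}$ is therefore bounded by
$C_na\eps$ on half of $B(x_y,1/2)$. Its gradient has length
$2a\eps\rho|y-y'|$, so that $|y-y'|\leq C_n/\rho$. It follows that a maximal
$1$-separated family of points $x_y$ has at least $c_n(r\rho)^{2n}$ elements. The
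balls of radius $1/2$ around them are disjoint, and $u\leq\max q_y+C_na\eps$ on
half of each of them. Hence $v_j\leq m+3\theta$ on a subset of $B(z_0,r)$ of
measure at least $c_nr^{2n}$.

By Step 1, we deduce that $v^*\leq v^*(z_0)-\theta/2$ on a subset of $B(z_0,r)$ of
measure at least $c_nr^{2n}/2$, for every small $r$. As $v^*$ is upper
semicontinuous, this contradicts the submean inequality at $z_0$.

Thus $v_j\to v^*$ locally uniformly on $B_{1/2}$. By \eqref{touch}, any quadratic
polynomial $\bar q$ touching $v^*$ strictly from below satisfies
$\Delta_0\bar q\leq0$. Hence $v^*$ is also superharmonic.
\end{proof}

\subsection{Second order estimate}

For a real quadratic polynomial $Q$, we write $A_Q:=(Q_{j\bar l})$ for its complex
Hessian, seen as a Hermitian form. We set $R:=\log^2k$.

\begin{lem}\label{flat}
For any $\Lambda\geq1$, there are $\vartheta,\eps_1\in\,]0,1/2[$ and $C_1>0$ such
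that the following holds for large $p$. Let $r\geq R/\sqrt k$ and
$1/k\leq\eps\leq\eps_1$. Assume that $\Lambda^{-1}\leq A_Q\leq\Lambda$, that
$\det A_Q=e^{f(x_0)}$, and that
\[
|\Phi-Q|\leq\eps r^2\,,\qquad|f-f(x_0)|\leq\eps_1\eps\qquad\text{on }B(x_0,r)\,.
\]
Then there is a real quadratic polynomial $Q'$ with $\det A_{Q'}=e^{f(x_0)}$ such
that $|\Phi-Q'|\leq\vartheta^{1/2}\eps(\vartheta r)^2$ on $B(x_0,\vartheta r)$ and
\[
|\nabla^2(Q'-Q)|+r^{-1}|\nabla(Q'-Q)(x_0)|\leq C_1\eps\,.
\]
\end{lem}
\begin{proof}
Choose complex affine coordinates $\zeta$ with $|\zeta|^2=kA_Q(z-x_0)$, so that
$d\lambda(\zeta)=k^ne^{f(x_0)}d\lambda(z)$. Set $u:=k(\Phi-Q)$ and
$\rho:=r\sqrt{k/\Lambda}$, so that $|u|\leq\Lambda\eps\rho^2$ on $B_\rho$. For any
$x\in B_{\rho/2}$, the function $k\Phi-u-|\zeta-x|^2$ is pluriharmonic, and can be
absorbed by multiplying functions with a holomorphic unit.

The extremal section in \eqref{balloc} thus gives a holomorphic function $F$ with
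$F(x)=1$ and
\[
\int_{B(x,\rho/4)}|F|^2e^{u(x)-u}\,dG_x\leq e^{f(x_0)-f(x)}\,.
\]
The mean of $\log|F|^2$ against a radial measure centred at $x$ is nonnegative.
Jensen's inequality then yields
\[
\int_{B(x,\rho/4)}(u-u(x))\,dG_x\geq-\eps_1\eps-O(k^{-\infty})\,.
\]
Next let $\ell$ be as in Lemma \ref{harm}\,$(b)$. Apply Lemma \ref{loc} to a
function $F$ with $|F|^2e^{-k\Phi}=e^{\ell-u-|\zeta-x|^2}$, and to a cut-off
supported in $B(x,\rho/4)$ and equal to $1$ on $B(x,\rho/8)$. The last term is
$O(k^Ce^{-c\rho^2})=O(k^{-\infty})$, and we get
\[
\int_{B(x,\rho/4)}e^{\ell-u}\,dG_x\geq e^{f(x_0)-f(x)}-O(k^{-\infty})\,.
\]

Given $\delta\in\,]0,1[$, Lemma \ref{harm} therefore applies with $\Lambda\eps$ in
place of $\eps$, provided $\eps_1$ is small enough. Let $h_2$ be the Taylor
polynomial of order two at $0$ of the resulting harmonic function. Its complex
Hessian is traceless and of size $O(\eps)$. We can thus choose $t=O(\eps^2)$ such
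that $Q':=Q+(h_2+t|\zeta|^2)/k$ has the required determinant. Interior estimates
for harmonic functions give the bounds on $Q'-Q$, as well as
\[
|\Phi-Q'|\leq C(\delta+\vartheta^3+\eps)\,\eps r^2\quad\text{on }B(x_0,\vartheta r)\,,
\]
for $\vartheta\leq1/(8\Lambda)$, with $C$ depending only on $n$ and $\Lambda$. It
remains to choose $\vartheta$, $\delta$ and $\eps_1$ small, in this order.
\end{proof}

\begin{prop}\label{C2}
We have $\Phi\to\Psi$ in $\CC^2$ on compact subsets of $B$, and
\begin{align}
|\nabla^2\Phi(x)-\nabla^2\Phi(y)|&\leq C\big(|x-y|^{1/2}+k^{-1/5}\big)\,,\label{holder}\\
|\nabla^l\Phi|&\leq C_l\,k^{l/2-1}\qquad\text{for all }l\geq2\,.\label{cauchy}
\end{align}
\end{prop}
\begin{proof}
Fix $\Lambda$ with $2/\Lambda\leq(\Psi_{j\bar l})\leq\Lambda/2$ on the compact set
under consideration. Choose first $\eps_*\leq\eps_1$ and then $r_0$ small, and set
$r_i:=\vartheta^ir_0$ and $\eps^{(i)}:=\vartheta^{i/2}\eps_*$. Let $Q_0$ be the
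Taylor polynomial of order two of $\Psi$ at $x_0$, corrected by
$o(1)|z-x_0|^2$ so that $\det A_{Q_0}=e^{f(x_0)}$. For large $p$, we have
$|\Phi-Q_0|\leq\eps_*r_0^2$ on $B(x_0,r_0)$.

Let $I$ be the last index with $r_I\geq R/\sqrt k$. Lemma \ref{flat} produces
inductively polynomials $Q_i$, for $i\leq I$, with
\[
|\Phi-Q_i|\leq\eps^{(i)}r_i^2\quad\text{on }B(x_0,r_i)\,.
\]
Indeed, the sum of the $C_1\eps^{(i)}$ is small, so that the bounds on $A_{Q_i}$
persist and the first two derivatives of $Q_i$ at $x_0$ stay bounded. The
oscillation of $f=b_p-\kappa\Phi$ on $B(x_0,r_i)$ is then at most $Cr_i$, which is
less than $\eps_1\eps^{(i)}$ by the choice of $r_0$.

In particular, $k|\Phi-Q_I|\leq k^{-1/4+o(1)}$ on $B(x_0,2/\sqrt k)$. Write the
affine part of $Q_I$ at $x_0$ as $2\,{\rm Re}\,g$ with $g$ holomorphic. If $\{s_j\}$
is an orthonormal basis for $H_p$, the holomorphic map $(s_je^{-pg})_j$ has
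squared norm $e^{p(\Phi-2{\rm Re}\,g)}$, which is bounded above and below on this
ball. Cauchy estimates for maps with values in a Hilbert space give
\eqref{cauchy}. Interpolating in the variable $\sqrt k(z-x_0)$, we then get
$|\nabla^2(\Phi-Q_I)(x_0)|\leq k^{-1/5}$ for large $p$.

Given $x,y$ with $|x-y|\leq r_0/2$, take the last $i\leq I$ with $r_i\geq2|x-y|$.
The polynomials $Q_i$ centred at $x$ and at $y$ differ by at most
$2\eps^{(i)}r_i^2$ on $B(x,r_i/2)$, so that their Hessians differ by
$O(\eps^{(i)})$. As $\nabla^2(Q_I-Q_i)=O(\eps^{(i)})$, this proves \eqref{holder}.
Together with uniform convergence, \eqref{holder} implies convergence in $\CC^2$.
\end{proof}

\subsection{Higher order estimates}

For a real continuous function $w$ on $\overline B_R\subset\C^n$, set
\[
\BB(w):=\log\max_F\frac{|F(0)|^2e^{-w(0)}}{\int_{B_R}|F|^2e^{-w}\,d\lambda}\,,
\]
where $F$ is holomorphic, and let $F_w$ be a maximizer of norm one. If $v$ is a
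complex function with $|v|\leq1/10$, the Toeplitz operator $T_v$ with symbol
$e^{-v}$ on the Bergman space of $w$ is within $1/9$ of the identity. For real $v$,
\[
\BB(w+v)=\BB(w)-v(0)+\log\langle T_v^{-1}F_w,F_w\rangle\,,
\]
and the right hand side is holomorphic in $v$. By Cauchy's inequalities, every
derivative $d^l\BB$ with $l\geq1$ is bounded for the uniform norm, independently
of $w$ and $R$. These derivatives vanish as soon as one argument is a
pluriharmonic polynomial, since adding such a polynomial to $w$ does not change
$\BB$. Moreover,
\begin{equation}\label{dB}
d\BB(w)[v]=\int_{B_R}v\,|F_w|^2e^{-w}\,d\lambda-v(0)\,.
\end{equation}
If $w$ is a Hermitian form, then $F_w$ is constant by circular symmetry.

\begin{lem}\label{eqn}
Set $w_x(\zeta):=k\Phi(x+\zeta/\sqrt k)$. Then
$\BB(w_x)=f(x)-n\log\pi+O(k^{-\infty})$, and the same holds for all derivatives
in $x$.
\end{lem}
\begin{proof}
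Restricting the extremal section in \eqref{balloc} gives
$\BB(w_x)\geq f(x)-n\log\pi$. The opposite inequality follows from Lemma
\ref{loc}, once we know that the mass of $|F_w|^2e^{-w}$ outside $B_{R/2}$ is
$O(k^{-\infty})$ for $w=w_x$.

For this, we use an argument of Berndtsson and Charpentier \cite{BC}. Subtract
from $w$ its affine part at $0$. By Proposition \ref{C2}, we have
$|\nabla^2w|\leq C$ and $(w_{j\bar l})\geq c$. Let $\chi_0$ be a radial bump function
of integral one on $B_1$, and set $g:=\chi_0e^w$. The Bergman projection $K$ of $g$
is the reproducing kernel at $0$. Set $v:=g-K$ and $\xi:=c'\sqrt{1+|\zeta|^2}$. Then
$ve^\xi$ is orthogonal to holomorphic functions for the weight $e^{-w-\xi}$, and
H\"ormander's estimate gives
\[
\int_{B_R}|v|^2e^{\xi-w}\,d\lambda\leq C\int_{B_R}|\dbar g+v\,\dbar\xi|^2e^{\xi-w}\,d\lambda\,.
\]
For small $c'$, the term $v\dbar\xi$ is absorbed, so that
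$\int|K|^2e^{\xi-w}d\lambda\leq C$. The squared norm of $K$ is $e^{\BB(w)}\geq c$,
hence the mass in question is $O(e^{-c'R/2})$.

By \eqref{cauchy}, each derivative in $x$ of the error term grows at most
polynomially in $k$, and the last statement follows by interpolation.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{interior}.}
We first show by induction that all derivatives of $\Phi$ are $k^{o(1)}$. Let
$j\geq1$, and assume this up to the order $j+1$. Let $\sigma\geq0$ be the infimum of
the exponents $\sigma'\geq0$ such that $\nabla^{j+2}\Phi=O(k^{\sigma'})$ on every
compact subset of $B$. It is finite by \eqref{cauchy}, and we have to show that
$\sigma=0$.

Let $\partial^\beta$ be a real derivative of order $j$, and apply it to the identity
of Lemma \ref{eqn}. Modulo affine functions of $\zeta$, a derivative of $w_x$ of
order $i$ in $x$ is bounded by $CR^2\sup|\nabla^{i+2}\Phi|$. By the chain rule and
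the induction hypothesis, we get
\[
d\BB(w_x)[\partial^\beta w_x]=k^{o(1)}\,.
\]
Fix $x_0$ and $\theta\in\,]0,1/5[$, and let $A$ be the complex Hessian of $\Phi$ at
$x_0$. For $x\in B(x_0,k^{-\theta})$, estimate \eqref{holder} shows that
$w_x=A+O(R^2k^{-\theta/2})$ modulo pluriharmonic polynomials. We can thus replace
$d\BB(w_x)$ by $d\BB(A)$, at the cost of an error $k^{\sigma-\theta/2+o(1)}$.

Let $\Gamma$ be the Gaussian probability density proportional to $e^{-kA(z)}$, and
let $v$ be the product of $\partial^\beta\Phi$ with a fixed cut-off equal to $1$ near
$x_0$. By \eqref{dB}, the function $g:=\Gamma*v-v$ satisfies
\[
k|g|\leq Y:=k^{o(1)}\big(1+k^{\sigma-\theta/2}\big)\quad\text{on }B(x_0,k^{-\theta})\,,
\]
where we may assume that $Y\geq1$. Write $\Gamma_i$ for the $i$-th convolution power
of $\Gamma$, and set $m:=\lfloor k^{1-3\theta}\rfloor$. Then
\[
v=\Gamma_m*v-g-\sum_{i=1}^{m-1}\Gamma_i*g\,.
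\]
For $1\leq i\leq m$, the $L^1$-norm of $\nabla^2\Gamma_i$ is at most $Ck/i$, and it is
$O(k^{-\infty})$ outside the ball of radius $k^{-\theta}$. Interpolation between
$|g|\leq Y/k$ and \eqref{cauchy}, at the scale $k^{-1/2}$ and with $l$ arbitrarily
large, gives $|\nabla^2g(x_0)|\leq k^{o(1)}Y$. Altogether,
\[
|\nabla^2v(x_0)|\leq k^{o(1)}\big(k^{3\theta}+Y\big)\,.
\]
Hence $\sigma\leq\max(3\theta,\sigma-\theta/2)$ for all small $\theta$, so that
$\sigma=0$. This completes the induction.

Modulo pluriharmonic polynomials, $w_x$ is now within $k^{-1/2+o(1)}$ of the complex
Hessian of $\Phi$ at $x$. Lemma \ref{eqn} then gives
$\log\det(\Phi_{j\bar l})=b_p-\kappa\Phi+O(k^{-1/3})$, and by interpolation the error
tends to zero in every $\CC^m$-norm. Moreover, \eqref{holder} and
$\nabla^3\Phi=k^{o(1)}$ show that $\Phi$ is bounded in $\CC^{2,1/2}$. The classical
Schauder estimates bound $\Phi$ in every $\CC^m$-norm, and the result follows.
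\qed

\section{Donaldson's iterations}

In this Section, we relate the differential of the Donaldson map to the Laplacian
of $\om_\infty$, and we finish the proofs of the main results. From now on, $f$
denotes a real function. For a K\"ahler form $\om=dd^c\Phi$, we write
$|\dbar f|_\om^2:=\Phi^{j\bar l}f_jf_{\bar l}$, which is $1/(4\pi)$ times the squared
Riemannian norm of $df$.

\subsection{The K\"ahler-Einstein Laplacian}

Let $W$ be the space of $f\in L^2(\nu_\infty)\cap W^{1,2}_{\rm loc}(\Om)$ for which
$\mathscr Q(f):=\int_\Om|\dbar f|^2_{\om_\infty}d\nu_\infty$ is finite. The subspace
$\CC_c^\infty(\Om)$ is dense in $W$. To see this, take an $\om_0$-psh function
$\xi\leq-1$ which is smooth on $\Om$ and tends to $-\infty$ along $X\setminus\Om$, and
set $g:=-\log(-\xi)$. Then $\om_0+dd^cg\geq dg\wedge d^cg$, so that
$\mathscr Q(g)<\infty$. The cut-offs $\chi(g+j)$ thus have energy tending to zero as
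$j\to+\infty$, and the claim follows by truncation. Hence $4\pi\mathscr Q$ is the
quadratic form of $\Delta$, with domain $W$.

The next Lemma prevents concentration at the singularities. The use of bounded
weights with large Hessian goes back to Catlin \cite{Cat}.

\begin{lem}\label{compact}
Let $f_p\in W^{1,2}_{\rm loc}(\Om)$ be such that
$\int_\Om(f_p^2+|\dbar f_p|^2_{\om_p})\,d\mu$ is bounded. Then $f_p$ has a
subsequence which converges in $L^2(\mu)$. The same holds with $\om_\infty$ in place
of $\om_p$.
\end{lem}
\begin{proof}
Fix a large number $M$. By Proposition \ref{unif}, the $\ph_p$ are equicontinuous.
Cover $X$ by balls $U_i'$ of $\IP^N$ of the same small radius, such that the doubled
balls $U_i$ overlap at most $C$ times, with $C$ independent of $M$. We choose the
radius so that $\om_p=dd^c\Phi_i$ on $U_i\cap X$ with $|\Phi_i|\leq1/M$.

The volume form $e^{-M\Phi_i-\kappa\ph_p}\mu$ is uniformly comparable to $\mu$ and has
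curvature $(M+\kappa)\om_p$. H\"ormander's estimate thus gives a decomposition
$f_p=g_{p,i}+v_{p,i}$ on $U_i\cap\Om$, with $g_{p,i}$ holomorphic and
\[
\int_{U_i}|v_{p,i}|^2\,d\mu\leq\frac CM\int_{U_i}|\dbar f_p|^2_{\om_p}\,d\mu\,.
\]
Square integrable holomorphic functions extend to $U_i\cap X$, and the extension map
is continuous by the closed graph theorem. By Montel's theorem, the $g_{p,i}$ are
therefore precompact in $L^2(U_i',\mu)$. Summing over $i$, we see that the sequence
$f_p$ lies within $CM^{-1/2}$ of a compact subset of $L^2(\mu)$, for every $M$. The
proof for $\om_\infty$ is the same.
\end{proof}

In particular, $\Delta$ has discrete spectrum, compare \cite{GPSS}, and its kernel
consists of the constants because $\Om$ is connected. We will need the following
singular form of the theorem of Lichnerowicz and Matsushima.

\begin{prop}\label{lich}
We have $\lambda_1>4\pi\kappa$.
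\end{prop}
\begin{proof}
We may assume that $\kappa>0$. Let $g\in\CC_c^\infty(\Om)$, and set
$\ph:=\ph_\infty+tg$ for small $t$. Square integrable holomorphic functions on $\Om$
are constant, so that H\"ormander's estimate gives for $f\in W$
\[
\int_\Om|\dbar f|^2_{\om_\ph}\,e^{-\kappa tg}\,d\nu_\infty
-\kappa\,\inf_{a\in\mathbb R}\int_\Om(f-a)^2e^{-\kappa tg}\,d\nu_\infty\geq0\,.
\]
For $t=0$, this shows that $\lambda_1\geq4\pi\kappa$. Suppose that $f$ is an
eigenfunction with eigenvalue $4\pi\kappa$. The left hand side then vanishes at $t=0$,
hence so does its derivative. Since $g$ is arbitrary, the vector field
$Z^j:=\Psi^{j\bar l}f_{\bar l}$ satisfies on $\Om$
\[
\nabla_{\bar l}\nabla_j(Z^j\bar Z^l)+\kappa|Z|^2-\kappa^2f^2=0\,.
\]
As $\nabla_jZ^j=-\kappa f$ and ${\rm Ric}_{j\bar l}=\kappa\Psi_{j\bar l}$, the left hand
side equals $|\dbar Z|^2$. Thus $Z$ is holomorphic on $\Om$.

Near a general point of a component $\{z_1=0\}$ of $D$ with coefficient $d$, the
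metric $\om_\infty$ is equivalent to $|z_1|^{-2d}|dz_1|^2+\sum_{j>1}|dz_j|^2$ by
\cite[Th.\,6.2]{GP}. Since $Z$ is square integrable, it extends holomorphically across
this component. If it is not tangent to it, then $|z_1|^{-4d}$ is integrable, so that
$2d<1$. The Euclidean Laplacian of $\Psi$ is $O(|z_1|^{-2d})$, hence $\Psi$ has bounded
gradient. As $-\kappa f$ is the divergence of $Z$ with respect to $\nu_\infty$, we get
$\kappa f=d\,Z^1/z_1+O(1)$, which contradicts $f\in L^2$.

By normality, $Z$ is therefore a vector field on $X$ preserving $D$. It vanishes
because $\Aut(X,D)$ is finite, and $f$ is constant. This is a contradiction.
\end{proof}

\subsection{Spectrum of the quantum channel}

Equip the space of $H_p$-Hermitian endomorphisms with the product
$\langle A,B\rangle:=\Tr[AB]/n_p$, and consider the Berezin symbol
$\sigma:=\sigma_{H_p}$ as a map into $L^2(\nu_p)$. Following \cite{IKPS,Ioo}, the
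\emph{quantum channel} and the \emph{Berezin transform} are
\[
\EE:=\sigma^*\sigma:A\longmapsto n_p\int_X\sigma(A)\,\Pi_{H_p}\,d\nu_p
\qquad\text{and}\qquad P:=\sigma\sigma^*\,.
\]
They have the same nonzero eigenvalues $1=\gamma_0\geq\gamma_1\geq\cdots$. For each
$x$, the value $Pf(x)$ is the mean of $f$ against the probability measure
$|s_x|^2e^{-k\ph_p}\mu$, where $s_x$ is an extremal section for \eqref{bal} with
$\|s_x\|=1$.

\begin{theorem}\label{spec}
For every $j\in\N$, we have $p\,(1-\gamma_j)\to\lambda_j/4\pi$ as $p\to+\infty$.
\end{theorem}
\begin{proof}
Let $f\in\CC_c^\infty(\Om)$, and let $x$ be in its support. By Lemma \ref{eqn}, the
rescaled restriction of $s_x$ to $B_R$ has norm at most $1$, and its scalar product
with $F_{w_x}$ has modulus $1-O(k^{-\infty})$. Formula \eqref{dB} thus gives
\[
k\,(Pf-f)(x)=d\BB(w_x)\big[kf(x+\cdot/\sqrt k)\big]+O(k^{-\infty})\,.
\]
By Theorem \ref{interior}, we may replace $w_x$ by the complex Hessian of $\Phi$ at $x$,
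with an error $o(1)$. The right hand side then tends to $\Psi^{a\bar b}f_{a\bar b}(x)$,
uniformly in $x$. Hence $p\int f\,(f-Pf)\,d\nu_p\to\mathscr Q(f)$, and the min-max
principle gives $\limsup p(1-\gamma_j)\leq\lambda_j/4\pi$.

For the converse, recall that on projective space, the Hamiltonian $\sigma(A)$ satisfies
$|\dbar\sigma(A)|^2=\sigma(A^2)-\sigma(A)^2$. Restriction to $X$ decreases the norm of a
covector, and the induced metric is $p\,\om_p$. As $H_p$ is balanced, we get
\[
\int_\Om|\dbar\sigma(A)|^2_{\om_p}\,d\nu_p\leq p\int_X\big(\sigma(A^2)-\sigma(A)^2\big)\,d\nu_p
=p\,\langle A,A-\EE(A)\rangle\,.
\]
Pass to a subsequence along which $p(1-\gamma_j)$ converges to its lower limit $\ell$.
Let $A_0,\dots,A_j$ be orthonormal eigenvectors of $\EE$ for $\gamma_0,\dots,\gamma_j$.
The functions $\sigma(A_i)$ are orthogonal in $L^2(\nu_p)$, with squared norms
$\gamma_i\to1$. By Lemma \ref{compact}, we may assume that they converge to an
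orthonormal family of $L^2(\nu_\infty)$. By Theorem \ref{interior} and lower
semicontinuity on compact subsets of $\Om$, every $f$ in the span of this family
satisfies $\mathscr Q(f)\leq\ell\int f^2d\nu_\infty$. Hence $\lambda_j/4\pi\leq\ell$.
\end{proof}

\subsection{Rates of convergence}

Set $\beta_p:=(1+\kappa/p)\gamma_1$. Theorem \ref{spec} gives \eqref{betap}, and
Proposition \ref{lich} shows that $\beta_p\in\,]0,1[$ for large $p$. Let $A$ be a
traceless $H_p$-Hermitian endomorphism, and set $H_t:=H_p(e^{tA}\cdot,\cdot)$. At $t=0$,
the derivative of $\nu_{\FS(H_t)}$ is $\frac\kappa p\sigma(A)\nu_p$, and that of
$\sigma_{H_t}(A)$ is $\sigma(A)^2-\sigma(A^2)$. Differentiating $\TT$ as in \cite{Ioo},
and differentiating \eqref{dDp}, we get
\begin{equation}\label{lin}
\begin{split}
d\TT(H_p)[A]&=\Big(1+\frac\kappa p\Big)\EE(A)\,,\\
p\,\frac{d^2}{dt^2}\Big|_{t=0}\DD_p(H_t)&=\big\langle A,A-d\TT(H_p)[A]\big\rangle
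\geq(1-\beta_p)\langle A,A\rangle\,.
\end{split}
\end{equation}

\medskip\noindent\textbf{Proof of Theorem \ref{mainth}.}
Existence is Proposition \ref{exist}, and uniform convergence is Proposition
\ref{unif}. By \eqref{lin} and the convexity of $\DD_p$, the balanced product is unique
up to scaling for large $p$. It remains to prove \eqref{mainfla}.

Let $u_p$ be $\ph_p-\ph_\infty$ minus its mean for $\nu_\infty$, and let $\|\cdot\|$ denote
the norm of $L^2(\nu_\infty)$. Integration by parts gives
\[
\DD(\ph_p)-\DD(\ph_\infty)=J_p-\frac1\kappa\log\int_Xe^{-\kappa u_p}\,d\nu_\infty\,,
\]
where the last term is absent if $\kappa=0$, and where
\[
J_p:=\frac1V\sum_{j=0}^{n-1}\frac{j+1}{n+1}\int_Xdu_p\wedge d^cu_p\wedge\om_\infty^j\wedge\om_p^{n-1-j}\,.
\]
As $u_p\to0$ uniformly, the last term equals $-(\kappa/2+o(1))\|u_p\|^2$. We claim that
\begin{equation}\label{quad}
\DD(\ph_p)-\DD(\ph_\infty)\geq c\,\|u_p\|^2\quad\text{for large }p\,.
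\end{equation}
Otherwise $u_p\neq0$ and $J_p\leq(\kappa/2+o(1))\|u_p\|^2$ along a subsequence. Since
$J_p\geq\mathscr Q(u_p)/(n+1)$, Lemma \ref{compact} allows us to assume that
$u_p/\|u_p\|$ converges in $L^2$ to a function $f$ of mean zero and norm one. On every
compact $K\subset\Om$, Theorem \ref{interior} gives
\[
J_p\geq\Big(\frac12-o(1)\Big)\int_K|\dbar u_p|^2_{\om_\infty}\,d\nu_\infty\,.
\]
Hence $\mathscr Q(f)\leq\kappa$, which contradicts Proposition \ref{lich}. This proves
\eqref{quad}.

By Proposition \ref{unif}, we get $\|u_p\|\leq Cp^{-\tau_0/2}$. All derivatives of $u_p$
are locally bounded on $\Om$ by Theorem \ref{interior}, and interpolation gives
\eqref{mainfla} for any $\tau<\tau_0/2$.
\qed

\medskip\noindent\textbf{Proof of Theorem \ref{gapth}.}
We have already proved that $\lambda_1>4\pi\kappa$ and that \eqref{betap} holds. The map
$\TT$ commutes with scaling, and thus acts on the quotient of $\Prod(\HH_p)$ by scalars.
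On this quotient, $\DD_p$ is proper by Proposition \ref{exist}. By Lemma \ref{basic}, it
strictly decreases under $\TT$ away from the class of $H_p$. Every orbit therefore
converges to this class.

Let $A_i$ be the traceless endomorphism which represents the class of $\TT^i(H)$ in
exponential coordinates at $H_p$. By \eqref{lin}, the linearized map is self-adjoint,
nonnegative and of norm $\beta_p$, so that $|A_{i+1}|\leq\beta_p|A_i|+C|A_i|^2$. Here and
below, the constants may depend on $p$ and $H$. As $A_i\to0$, this sequence decays
geometrically, and the same inequality then gives $|A_i|\leq C\beta_p^i$. Moreover, Lemma
\ref{basic} yields
\[
0\leq E_p(\TT^{i+1}(H))-E_p(\TT^i(H))\leq\DD_p(\TT^i(H))-\DD_p(H_p)\leq C\beta_p^{2i}\,.
\]
The determinant of $\TT^i(H)$ thus converges at least as fast, which proves
\eqref{expcv}.

Finally, write $A=A'+A''$, where $A'$ is the component of $A$ in the eigenspace of
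$\beta_p$. Near $0$, the cone $\{|A''|\leq|A'|\}$ is invariant under the iteration, and
$|A'_{i+1}|\geq(\beta_p-C|A_i|)\,|A_i'|$ on it. Any nontrivial orbit starting in this cone
close enough to $0$ satisfies $|A_i|\geq c\beta_p^i$, so that $\beta_p$ is optimal.
\qed

\begin{thebibliography}{99}\small
\bibitem{BS} G. Barles and P. Souganidis, \emph{Convergence of approximation schemes for fully nonlinear second order equations}, Asymptotic Anal. 4 (1991).
\bibitem{Ber13} R. Berman, \emph{Relative K\"ahler-Ricci flows and their quantization}, Anal. PDE 6 (2013).
\bibitem{Ber16} R. Berman, \emph{K-polystability of $\Q$-Fano varieties admitting K\"ahler-Einstein metrics}, Invent. Math. 203 (2016).
\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
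\bibitem{BBGZ} R. Berman, S. Boucksom, V. Guedj and A. Zeriahi, \emph{A variational approach to complex Monge-Amp\`ere equations}, Publ. Math. IH\'ES 117 (2013).
\bibitem{BW} R. Berman and D. Witt Nystr\"om, \emph{Complex optimal transport and the pluripotential theory of K\"ahler-Ricci solitons}, arXiv:1401.8264.
\bibitem{Bern} B. Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. 169 (2009).
\bibitem{BC} B. Berndtsson and P. Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. 235 (2000).
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem{BX} H. Blum and C. Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. 190 (2019).
\bibitem{BLY} J.-P. Bourguignon, P. Li and S.-T. Yau, \emph{Upper bound for the first eigenvalue of algebraic submanifolds}, Comment. Math. Helv. 69 (1994).
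\bibitem{Cat} D. Catlin, \emph{Global regularity of the $\dbar$-Neumann problem}, Proc. Sympos. Pure Math. 41 (1984).
\bibitem{CGZ} D. Coman, V. Guedj and A. Zeriahi, \emph{Extension of plurisubharmonic functions with growth control}, J. Reine Angew. Math. 676 (2013).
\bibitem{Dar} T. Darvas, \emph{Metric geometry of normal K\"ahler spaces, energy properness, and existence of canonical metrics}, Int. Math. Res. Not. (2017).
\bibitem{Dem} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\dbar$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ec. Norm. Sup\'er. 15 (1982).
\bibitem{Don01} S. K. Donaldson, \emph{Scalar curvature and projective embeddings, I}, J. Differential Geom. 59 (2001).
\bibitem{Don09} S. K. Donaldson, \emph{Some numerical results in complex differential geometry}, Pure Appl. Math. Q. 5 (2009).
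\bibitem{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Singular K\"ahler-Einstein metrics}, J. Amer. Math. Soc. 22 (2009).
\bibitem{GL} V. Guedj and C. H. Lu, \emph{Quasi-plurisubharmonic envelopes 1: uniform estimates on K\"ahler manifolds}, arXiv:2106.04273.
\bibitem{GP} H. Guenancia and M. P\u aun, \emph{Conic singularities metrics with prescribed Ricci curvature: general cone angles along normal crossing divisors}, J. Differential Geom. 103 (2016).
\bibitem{GPSS} B. Guo, D. H. Phong, J. Song and J. Sturm, \emph{Sobolev inequalities on K\"ahler spaces}, arXiv:2311.00221.
\bibitem{GPT} B. Guo, D. H. Phong and F. Tong, \emph{On $L^\infty$ estimates for complex Monge-Amp\`ere equations}, Ann. of Math. 198 (2023).
\bibitem{Ioo} L. Ioos, \emph{Anticanonically balanced metrics on Fano manifolds}, Ann. Global Anal. Geom. 62 (2022).
\bibitem{IKPS} L. Ioos, V. Kaminker, L. Polterovich and D. Shmoish, \emph{Spectral aspects of the Berezin transform}, Ann. H. Lebesgue 3 (2020).
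\bibitem{Kel} J. Keller, \emph{Ricci iterations on K\"ahler classes}, J. Inst. Math. Jussieu 8 (2009).
\bibitem{Kol} S. Ko\l odziej, \emph{The complex Monge-Amp\`ere equation}, Acta Math. 180 (1998).
\bibitem{LTW} C. Li, G. Tian and F. Wang, \emph{The uniform version of Yau-Tian-Donaldson conjecture for singular Fano varieties}, Peking Math. J. 5 (2022).
\bibitem{LXZ} Y. Liu, C. Xu and Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. 196 (2022).
\bibitem{Oda} Y. Odaka, \emph{The Calabi conjecture and K-stability}, Int. Math. Res. Not. (2012).
\bibitem{PT} M. P\u aun and S. Takayama, \emph{Positivity of twisted relative pluricanonical bundles and their direct images}, J. Algebraic Geom. 27 (2018).
\bibitem{RT} J. Ross and R. Thomas, \emph{Weighted projective embeddings, stability of orbifolds, and constant scalar curvature K\"ahler metrics}, J. Differential Geom. 88 (2011).
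\bibitem{RTZ} Y. Rubinstein, G. Tian and K. Zhang, \emph{Basis divisors and balanced metrics}, J. Reine Angew. Math. 778 (2021).
\bibitem{Sav} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).
\bibitem{Sun} J. Sun, \emph{Projective embedding of degenerating family of K\"ahler-Einstein manifolds with normal crossing limit}, arXiv:2609.03845.
\bibitem{Tak} R. Takahashi, \emph{Geometric quantization of coupled K\"ahler-Einstein metrics}, Anal. PDE 14 (2021).
\bibitem{Wan} X. Wang, \emph{Canonical metrics on stable vector bundles}, Comm. Anal. Geom. 13 (2005).
\bibitem{WX} X. Wang and C. Xu, \emph{Nonexistence of asymptotic GIT compactification}, Duke Math. J. 163 (2014).
\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).
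\end{thebibliography}
\end{document}
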